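# Quasilinear geometric optics with boundary amplification, and the kink modes of supersonic vortex sheets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Artola and Majda predicted in 1987 that a sound wave of wavelength ε and amplitude ε², striking a supersonic vortex sheet at a critical angle, generates waves of amplitude ε that steepen in a time of order one. We prove that exact solutions of the compressible Euler equations behave in this way. They exist on a time interval independent of ε and follow the expansion to all orders, up to any time before the leading profile breaks. The result holds, in any dimension, for quasilinear wave equations coupled through a weakly stable fixed or free boundary.

## 1. Introduction

### 1.1. Previous results

Weakly stable hyperbolic boundary problems, the class WR of [4], amplify some oscillations by a factor 1/ε. This is the formal mechanism behind Mach stem formation [13] and the kink modes of vortex sheets [2]. The basic question is whether exact solutions of the *quasilinear* equations exist for a time independent of ε and follow the formal expansions. The best previous results are these.

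* Coulombel and Secchi [8] proved short-time existence of supersonic vortex sheets. Their theorem gives no uniform lifespan for the oscillating data considered here.
* Amplification was justified for linear problems in [5] and for semilinear problems in [7, 9]. The singular pseudodifferential calculus of Coulombel, Guès and Williams [6] was built for the semilinear case.
* For quasilinear problems, Coulombel and Williams [10] constructed approximate wavetrain solutions of any order, and left the existence of nearby exact solutions open. Kilque [11] studied transverse instability through the profile equations. The recent analysis of nonisentropic kink modes [12] is formal.
* Williams [14] proved uniform estimates for certain linear models with constant principal part and an oscillating zeroth-order term. He noted that no such estimates were known for the true linearized problems, and that the obstacle might be insurmountable.

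We obtain an estimate for the true linearized problem and use it to construct exact solutions. To our knowledge, this is the first justification of this amplification regime for a quasilinear problem.

### 1.2. The result for vortex sheets

Consider the two-dimensional isentropic Euler equations with a smooth pressure law, normalized by $p'(1)=1$. Put $\mathcal G=1+p''(1)/2$ and $x=x_1$. A *vortex sheet solution* is smooth on each side of a curve $x_2=\psi(t,x)$. The curve is transported by both flows, and the pressure is continuous across it. The reference solution has density 1 and velocity $(\pm M,0)$ in $\pm x_2>0$, with $M>\sqrt2$.

Fix one of the three kink speeds
$$c\in\{0,\pm c_*\},\qquad c_*^2=M^2+1-\sqrt{4M^2+1}.$$
Define
$$m_\pm=\pm M-c,\qquad \omega(m)=-m\sqrt{1-m^{-2}},\qquad \Theta(m)=m^2/\omega(m),$$
and write $\omega_\pm=\omega(m_\pm)$, $\Theta=\Theta(m_+)$. With $y=\pm(x_2-\psi)$, the radiated and incident phases are
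$$\phi_\pm=x-ct+\omega_\pm y,\qquad \phi'_\pm=x-ct-\omega_\pm y .$$
Let $\mathsf X_\pm=\partial_t+(\pm M-1/m_\pm)\partial_x-(\omega_\pm/m_\pm)\partial_y$, and obtain $\mathsf X'_\pm$ by changing the sign of $\omega_\pm$. The Artola–Majda system is
$$
\begin{aligned}
&\mathsf X'_\pm q^\pm=0,\\
&\mathcal D\,(\partial_t+c\partial_x)\sigma+\mathcal K\,\partial_\theta(\sigma^2)=2\partial_\theta(q^+-q^-)|_{y=0},\\
&\mathsf X_\pm p^\pm-\mathcal G m_\pm\, p^\pm\partial_\theta p^\pm=0,\qquad p^\pm|_{y=0}=-\Theta\sigma ,
\end{aligned}\tag{1}
$$
where $\theta\in\mathbb T$ and
$$\mathcal D=\Theta'(m_+)+\Theta'(m_-)\ne0,\qquad \mathcal K=(1-\tfrac12\mathcal G\Theta^2)(\omega_+^{-2}-\omega_-^{-2}).$$
At $t=0$ take $\sigma=p^\pm=0$ and $q^\pm=q_0^\pm\in C_c^\infty(\mathbb R\times(0,\infty)\times\mathbb T)$, with zero mean in $\theta$. Let $T_*$ be the lifespan of the smooth solution of (1).

**Theorem 1.** *There is a family of initial data, smooth and irrotational on each side of the flat sheet, equal to the reference flow near it, and within $O(\varepsilon^2)$ of the reference flow everywhere, such that*
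$$p-p(1)=\varepsilon^2q_0^\pm(x,y,\phi_\pm'/\varepsilon)+O(\varepsilon^3)\quad\text{at }t=0$$
*and the following holds. For every $T<T_*$ and all small $\varepsilon$, the Euler equations have a vortex sheet solution on $[0,T]$ with these data, and*
$$\partial_x\psi=\varepsilon\,\sigma\Big(t,x,\frac{x-ct}{\varepsilon}\Big)+O(\varepsilon^2),\qquad p-p(1)=\varepsilon\,p^\pm\Big(t,x,y,\frac{\phi_\pm}{\varepsilon}\Big)+O(\varepsilon^2).$$
*The errors are uniform and their first derivatives are $O(\varepsilon)$. The expansion continues to all orders.*

No smallness of $q_0^\pm$ is required. The next statement describes the onset of a kink.

**Corollary 2.** *Let $c=-c_*$ and $\varkappa=|\omega_+|$. Suppose $\mathcal G(1+\varkappa^{-1})(1+\varkappa^{-2})>2$; for adiabatic exponent $1.4$ this holds when $\sqrt2<M\le1.8$. Then the incident wave can be chosen so that $T_*=1$ and, for $t<1$ close to 1,*
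$$\lim_{\varepsilon\to0}\ \sup_x|\partial_x^2\psi(t,x)|=\frac{\mathcal D}{2\mathcal K\,(1-t)} .$$

Theorem 1 is a case of the general Theorem 3 below. We do not treat pulses, or the shock problem of [13], where several phases are radiated into one medium. We make no claim at or after time $T_*$.

### 1.3. Method

The danger is that the radiated wave scatters a perturbation back to the boundary, where it is amplified again. But two non-parallel null covectors are never Lorentz-orthogonal, so this interaction is nonresonant. Lemma 7 removes it by a normal form. The algebraic fact is familiar from the theory of null forms, and integration by parts against nonresonant phases appears in [14].

The microlocal cutoffs leave an error that loses a derivative. We make this error exponentially small in the Laplace parameter, absorb it by a small causal dissipation, and remove the dissipation during a Nash–Moser iteration.

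## 2. The general theorem

Let $x\in\mathbb R^{d-1}$, $d\ge2$. The operators $d$ and div act in space-time. We consider finitely many media, indexed by $\iota$, each with its own normal coordinate $Y$:
$$
\begin{aligned}
&\operatorname{div} f_\iota(d\varphi_\iota)=0 &&\text{in } Y>o_\iota\psi(t,x),\quad o_\iota=\pm1,\\
&\mathcal B\big((d\varphi_\iota)_\iota,d\psi\big)=\varepsilon^2G(t,x,\phi_0/\varepsilon)&&\text{on the boundary}.
\end{aligned}\tag{2}
$$
There are as many boundary conditions as unknowns. For a fixed boundary, delete $\psi$ throughout.

The functions $f_\iota,\mathcal B$ are real, smooth and vanish at 0. The matrices $f_\iota'$ are symmetric, and $g_{0,\iota}=f_\iota'(0)$ satisfies
$$P_{0,\iota}:=\operatorname{div}(g_{0,\iota}\,d\,\cdot)=\partial_Y^2+\Delta_x-D_\iota^2,\qquad D_\iota=\lambda_\iota\partial_t+M_\iota\cdot\nabla_x,\quad\lambda_\iota>0 .$$
We drop $\iota$ when discussing one medium.

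For $\zeta=(\gamma,\tau,\eta)\neq0$ with $\gamma\ge0$, put $z=(\gamma+i\tau,i\eta)$ and
$$\mathsf n_0=\sqrt{D(z)^2+|\eta|^2},\qquad \operatorname{Re}\mathsf n_0\ge\lambda\gamma,$$
extended continuously to $\gamma=0$. A point is *hyperbolic* if $\gamma=0$ and $\mathsf n_0^2<0$. Inserting $\varphi_\iota=a_\iota e^{z\cdot(t,x)-\mathsf n_{0,\iota}Y}$ and $\psi=a_\psi e^{z\cdot(t,x)}$ into $\mathcal B'(0)$ defines the square Lopatinskii matrix $\mathbb L_0(\zeta)$. We assume:

**(WR)** *Every zero of $\det\mathbb L_0$ is hyperbolic for all the media, and $\partial_\tau\det\mathbb L_0\ne0$ there.*

Such zeros are called *critical*. They have $\eta\ne0$, by homogeneity. Near them, on $\gamma=0$, the functions $\omega=i\mathsf n_0$ and $\mathbb M=\mathbb L_0/i$ are real. Condition (WR) implies $|\mathbb L_0^{-1}|\le C/\gamma$.

Let $\phi_0=\tau_*t+\eta_*\cdot x$ with $(0,\tau_*,\eta_*)$ critical, and evaluate $\omega$ there. Flatten the boundary by
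$$Y=y+\Psi,\qquad \Psi=o\,\chi(y)\,\psi\big(t,x+y\,\omega\eta_*/|\eta_*|^2\big),$$
where $\chi\in C_c^\infty$ equals 1 near 0. Put $X=(t,x,y)$, $\phi=\phi_0+\omega y$ and $\phi'=\phi_0-\omega y$. The oblique extension ensures that an oscillation of $\psi$ with phase $\phi_0$ gives an oscillation of $\Psi$ with the null phase $\phi$.

Let $\mathsf K$ be the Jacobian matrix of this change of variables, $J=\det\mathsf K=1+\Psi_y$, and let $u$ be the pullback of $\varphi$. The interior equation becomes
$$\operatorname{div}\mathsf F(du,d\Psi)=0,\qquad \mathsf F=J\,\mathsf K^{-1}f(\mathsf K^{-T}du).$$
We write the whole flattened problem as $\mathcal P(\mathbf u)=0$, where $\mathbf u=((u_\iota),\psi)$, and seek
$$u\sim\sum_{n\ge2}\varepsilon^nu_n(X,\phi/\varepsilon,\phi'/\varepsilon),\qquad \psi\sim\sum_{n\ge2}\varepsilon^n\psi_n(t,x,\phi_0/\varepsilon).\tag{3}$$

Let $\mathsf X,\mathsf X'$ be the vector fields $g_0(d\phi,d\,\cdot)$ and $g_0(d\phi',d\,\cdot)$, normalized to have time component 1. The first points into $y>0$, and the second points out of it. Section 3 derives the leading system
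$$
\begin{aligned}
&\mathsf X'_\iota w'_\iota=0,\\
&(\partial_t+\mathbf c\cdot\nabla_x)\sigma+k_0\partial_\theta(\sigma^2)=\partial_\theta\,\mathbf k\cdot(w'|_{y=0},G),\\
&\mathsf X_\iota w_\iota+k_\iota\partial_\theta(w_\iota^2)=0,\qquad w_\iota|_{y=0}=a_{*,\iota}\,\sigma ,
\end{aligned}\tag{4}
$$
whose coefficients are real constants. Prescribe $G\in C_c^\infty(\{t>0\})$ and $w'|_{t=0}\in C_c^\infty(\{y>0\})$. Both are periodic in the fast variable, and $w'$ has zero mean. Take $\sigma=w=0$ initially, and let $T_*$ be the smooth lifespan of (4).

A family is $O(\varepsilon^\infty)$ if each of its Sobolev norms is $O(\varepsilon^K)$ for every $K$. It *vanishes near the corner* if, for some fixed $t_0>0$, we have $\psi=0$ for $t\le t_0$ and $u=0$ for $t,y\le t_0$.

**Theorem 3.** *Assume (WR). Problem (2) has a formal solution (3) on $[0,T_*)$, vanishing near the corner, whose leading amplitudes solve (4).*

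*Let $T<T_*$. Let $\mathbf u^a$ vanish near the corner and differ by $O(\varepsilon^\infty)$ from a Borel sum of (3) on $[0,T]$. For small $\varepsilon$ there is a unique solution $\mathbf u\in H^\infty$ of $\mathcal P(\mathbf u)=0$ on $[0,T]$ with $(\mathbf u,\partial_t\mathbf u)=(\mathbf u^a,\partial_t\mathbf u^a)$ at $t=0$. It satisfies $\mathbf u-\mathbf u^a=O(\varepsilon^\infty)$.*

## 3. The formal solution

This construction is of the type carried out in [2, 10]. Let $(\theta,\theta')\in\mathbb T^2$ be the fast variables. Put $d_f=d\phi\,\partial_\theta+d\phi'\partial_{\theta'}$, and let $\operatorname{div}_f$ be the corresponding divergence. The coefficient of $\varepsilon^n$ in $(du,d\Psi)$ is
$$V_n=(d_fu_{n+1}+du_n,\ d_f\Psi_{n+1}+d\Psi_n),$$
and $\Psi_n$ does not depend on $\theta'$. The coefficient of $\varepsilon^n$ in the nonlinear part of $\mathsf F$ is a polynomial $N_n(V_1,\dots,V_{n-1})$, homogeneous of weight $n$ when $V_j$ has weight $j$. The interior equations are
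$$
\begin{aligned}
-4\omega^2\partial_\theta\partial_{\theta'}u_{n+1}&+2g_0(d\phi,d\partial_\theta u_n)+2g_0(d\phi',d\partial_{\theta'}u_n)\\
&+P_0u_{n-1}+\operatorname{div}_fN_n+\operatorname{div}N_{n-1}=0.
\end{aligned}\tag{$E_n$}
$$

Split each profile as $\bar u+u^r+u^i+u^m$. These parts contain, respectively, the zero Fourier mode, the nonzero modes in $\theta$ alone, those in $\theta'$ alone, and the mixed modes. Let $a_n=(u_n^r|_{y=0},\psi_n-\bar\psi_n)$.

Call $(B_n)$ the boundary equation at order $\varepsilon^n$, where $\theta=\theta'$. Its oscillating part prescribes $\mathbb M\partial_\theta a_{n+1}$. By (WR), $\mathbb M(\tau_*,\eta_*)$ has a one-dimensional kernel $\mathbb Ra_*$ and left kernel $\mathbb R\mathbf l$, and $\mathbf l\,\partial_\tau\mathbb M\,a_*\ne0$.

At the start of stage $n\ge2$ we assume the following.

* The profiles of index less than $n$ are known, and so are $u_n^i,u_n^m$.
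* $(E_j)$ holds for $j<n$, as do the mean and the $i$-part of $(E_n)$.
* $(B_j)$ holds for $j<n-1$, the mean of $(B_{n-1})$ holds, and its oscillating part is solvable for $a_n$.

This is true for $n=2$ with $u_2^i=u_2^m=0$.

**Step 1: $u_{n+1}^m$ and $u_{n+1}^i$.** The mixed part of $(E_n)$ determines $u_{n+1}^m$, without small divisors. The $i$-part of $(E_{n+1})$ is a transport equation along $\mathsf X'$ for $u^i_{n+1}$, which needs only initial data. We check that the source terms are known.

For $n=2$, $V_1$ is independent of $\theta'$ and has zero mean. Hence $u_3^m=0$, $V_2^m=0$ and $N_3^i=0$. Thus $w'=\partial_{\theta'}u_3^i$ solves $\mathsf X'w'=0$, and we give it the prescribed data.

For $n\ge3$, the unknown part of $V_{n-1}$ is of type $r$. Once $u^m_{n+1}$ is found, the unknown part of $V_n$ has no mixed modes. In $N_n$, the factor $V_{n-1}$ is multiplied only by $V_1$. In $N_{n+1}$, unknown terms occur only in the products $V_nV_1$, $V_{n-1}V_2$ and $V_{n-1}V_1V_1$. None of the unknown terms therefore contributes to $N_n^m$, $N_n^i$ or $N_{n+1}^i$. We take zero initial data.

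**Step 2: $a_n$.** By $(B_{n-1})$, $\partial_\theta a_n=\sigma_na_*+{}$known terms. The solvability condition for $(B_n)$ is obtained by applying $\mathbf l$ to its oscillating part. Eliminate $\partial_yu_n^r$ from this condition using the $r$-part of $(E_n)$, which is imposed in Step 3. Since
$$g_0(d\phi,d\,\cdot)=\omega\,(\partial_y-\nabla_{\tau,\eta}\omega\cdot\nabla_{t,x}),$$
the linear terms in $a_n$ combine into $\mathbf l\,\nabla_{\tau,\eta}\mathbb M\cdot\nabla_{t,x}a_n$.

Differentiate in $\theta$ and divide by $\mathbf l\,\partial_\tau\mathbb M\,a_*$. For $n=2$ this gives the second equation of (4), with $\sigma=\sigma_2$. For $n\geq3$ it gives the linearization of that equation at $\sigma$, with a known source of zero mean. We solve it with zero initial data.

**Step 3: $u_n^r$.** Solve the $r$-part of $(E_n)$ with the boundary value from Step 2 and zero initial data. For $n\ge3$ this is a linear transport equation for $\partial_\theta u_n^r$.

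For $n=2$, note that if $du=w\,d\phi$ and $d\Psi\parallel d\phi$, then $d\phi\cdot\mathsf F=d\phi\cdot f(w\,d\phi/J)$. Because $d\phi$ is null, the quadratic part of this expression is a multiple of $w^2$. So $w=\partial_\theta u_2^r$ solves the last equation of (4).

**Step 4: the means.** The means of $(E_{n+1})$ and $(B_n)$ form the constant-coefficient linearized problem for $(\bar u_n,\bar\psi_n)$, with known sources. First solve the interior Cauchy problem with zero data. The remaining boundary data vanish for small $t$, and we remove them by the Fourier–Laplace transform, using $|\mathbb L_0^{-1}|\le C/\gamma$.

This closes the induction. All profiles are $H^\infty$ on $[0,T]$ for $T<T_*$. By finite propagation speed they vanish near the corner, with one $t_0$ for all $n$. A Borel sum at the level of profiles gives $\mathbf u^b$ with $\mathcal P(\mathbf u^b)=O(\varepsilon^\infty)$.

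## 4. The uniform linear estimate

### 4.1. Statement

The indices $j,l$ run over the tangential variables $(t,x)$ and are summed. Put $a=(u|_{y=0},\psi)$ and $\partial_gu=(g\,du)^y$. Consider
$$P_\iota u_\iota=\operatorname{div}(g_\iota du_\iota),\qquad \mathbf B(u,\psi)=B^j\partial_ja+B^y\partial_gu+ba .\tag{5}$$
The coefficients are real and $g$ is symmetric. Let $B_0$ denote the coefficients of $\mathcal B'(0)$. We assume that $g-g_0$, $B-B_0$ and $b$ are $H^\infty$ on the whole space, with compact support in $t$.

Write $h=\int e^{iX\cdot\Xi}\hat h(\Xi)\,d\Xi$, with $\Xi=(\xi,\nu)$ and $\nu$ dual to $y$. Let $\mathsf d(\Xi)=\operatorname{dist}(\Xi,\mathbb R\,d\phi)$. Assume there is a number $N$ such that, for every integer $s\ge0$ and some $R=R_s\ge1$, the weight $W=(1+|\cdot|/R)^s$ satisfies
$$
\begin{aligned}
&\int(1+\varepsilon|\Xi|)^2(1+\mathsf d)\,W\,|\widehat{g-g_0}|\,d\Xi\le N\varepsilon,\\
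&\int W\big((\varepsilon^{-1}+|\xi|)|\widehat{B-B_0}|+|\hat b|\big)d\xi\le N .
\end{aligned}\tag{H}
$$

In this section unknowns and data are multiplied by $e^{-\gamma t}$, $\gamma\ge1$, so that $\partial_j$ has symbol $z_j$. Let $\Lambda$ and $W(D)$ be the tangential multipliers with symbols $|\zeta|$ and $W(\zeta)$. Set
$$|a|=\|W(D)a\|_{L^2},\qquad\|u\|^2=\int_0^\infty|u(y)|^2dy .$$
Constants $C,c$ depend only on $N$, on $\phi_0$ and on the constant-coefficient problem. **They do not depend on $s$ unless they carry a subscript $s$.** We write $O(\beta)$ for an operator of norm at most $C\beta$, uniformly in $y$.

For $\delta>0$ put $\zeta^\delta=(\gamma+\delta|\eta|,\tau,\eta)$. Let $\mathbb D_\delta$ be the multiplier with symbol $\mathbb L_0(\zeta^\delta)-\mathbb L_0(\zeta)$. This symbol is holomorphic in $\gamma+i\tau$ and bounded by $C\sqrt\delta\,|\zeta|$. Hence $\mathbb D_\delta$ comes from a real causal operator that does not depend on $\gamma$, and
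$$|\mathbb D_\delta a|\le C\sqrt\delta\,|\Lambda a|.\tag{6}$$

**Theorem 4.** *Assume (WR) and (H). There are $\varepsilon_0,\delta_0,C_0,C$ independent of $s$, and numbers $\gamma_s$, all independent of $R$, with the following property. For $\varepsilon\le\varepsilon_0$ and $\delta\le\delta_0$, the problem*
$$Pu=F,\qquad \mathbf B(u,\psi)+\mathbb D_\delta a=\Phi$$
*has a causal solution operator, and*
$$\|u\|+|a|\le C(\|F\|+|\Phi|)\qquad\text{for }\gamma\ge\gamma_s+C_0\log(1/\delta).$$
*For data vanishing in the past, the solution does not depend on $s,R,\gamma$. Every $H^\infty$ solution vanishing in the past is given by this operator.*

### 4.2. A calculus

Let $v=g-g_0$. A *symbol of order $j$* is a function $\mathsf a(v,\zeta)$, holomorphic for $v$ in a fixed polydisc around 0, with $|\partial_\zeta^\alpha\mathsf a|\le C_\alpha|\zeta|^{j-|\alpha|}$. Derivatives and shifts in $\zeta$ refer to $(\tau,\eta)$. Real parts and adjoints of symbols are taken for real $v$ and extended holomorphically. The polydisc may shrink finitely many times.

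Let $\operatorname{Op}(\mathsf a)$ be the usual tangential quantization of $\mathsf a(v(X),\zeta)$. Write $\mathsf a_0=\mathsf a(0,\zeta)$ and $\mathsf a_1=\mathsf a-\mathsf a_0$.

The weight in (H) is submultiplicative. Expanding in powers of $v$ therefore gives a function $\mathsf v\ge0$ such that the Fourier transform in $X$ satisfies $|\partial_\zeta^\alpha\hat{\mathsf a}_1(\Xi,\zeta)|\le C|\zeta|^{j-|\alpha|}\mathsf v(\Xi)$, and such that
$$\mathsf f:=(\varepsilon^{-1}+|\Xi|)\mathsf v\quad\text{satisfies}\quad\int(1+\varepsilon|\Xi|)(1+\mathsf d)\,W\,\mathsf f\,d\Xi\le C.\tag{7}$$

For an *amplitude* $k(\Xi,v,\zeta)$, holomorphic in $v$, define
$$[k]=\int e^{iX\cdot\Xi}\operatorname{Op}\big(k(\Xi,\cdot,\cdot)\big)\,d\Xi .$$
Multiplication by $e^{iX\cdot\Xi}$ has norm at most $W(\Xi)$, and multiplication by $v$ has norm at most $N\varepsilon$. Expanding in $v$ gives
$$[k]=O\Big(\int W\sup_{v,\zeta}|k|\,d\Xi\Big),\quad\text{with an extra factor }\varepsilon\text{ if }k|_{v=0}=0.\tag{8}$$
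We have $\operatorname{Op}(\mathsf a_1)=[\hat{\mathsf a}_1]$. For $k$ independent of $v$ there is the exact formula
$$\operatorname{Op}(\mathsf a)[k]=[\mathsf a(v,\zeta+\xi)\,k].\tag{9}$$

**Lemma 5.**

1. *If $\mathsf a$ has order $j$ and $|\beta|\le1$, then $\Lambda^\beta\operatorname{Op}(\mathsf a_1)\Lambda^{-\beta-j}=O(\varepsilon+|\beta|/\gamma)$.*
2. *If one of $\mathsf a,\mathsf b$ has order 0 and the other has order 1, then $\operatorname{Op}(\mathsf a)\operatorname{Op}(\mathsf b)=\operatorname{Op}(\mathsf{ab})+O(1)$.*
3. *If $\mathsf a$ has order 1, then $\operatorname{Op}(\mathsf a)^*=\operatorname{Op}(\mathsf a^*)+O(1)$ on $L^2$.*
4. *Let $|k(\Xi,\zeta)|\le C|\zeta|\mathsf v$. Conjugation by $\Lambda$ changes $[k]$ by $O(1)$. Conjugation by $W(D)$ changes it by $O_s(1)$ on $L^2$.*

*Proof.* For (1), use (8) and $(|\zeta+\xi|/|\zeta|)^\beta\le1+|\beta||\xi|/\gamma$.

By (9), the error in (2) has amplitude $(\mathsf a(\zeta+\xi)-\mathsf a(\zeta))\hat{\mathsf b}_1$. The difference is $O(|\xi|/|\zeta|)$ in order 0 and $O(|\xi|)$ in order 1, so the amplitude is $O(\mathsf f)$. The error in (3) has amplitude $\widehat{\mathsf a_1^*}(\Xi,\zeta+\xi)-\widehat{\mathsf a_1^*}(\Xi,\zeta)=O(\mathsf f)$.

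For (4), use $\big||\zeta+\xi|-|\zeta|\big|\le|\xi|$ and $|W(\zeta+\xi)/W(\zeta)-1|\le s|\xi|W(\xi)/|\zeta|$. ∎

The lemma uses only $\int W\mathsf f\le C$. It therefore also holds on the boundary, with $v$ collecting all the $g_\iota-g_{0,\iota}$ and $B-B_0$.

### 4.3. The Dirichlet problem

Put
$$e=1/g^{yy},\quad e^j=eg^{yj},\quad e^{jl}=g^{jl}-eg^{yj}g^{yl},\quad r=-e^{jl}z_jz_l .$$
For $U=(u,\Lambda^{-1}\partial_gu)$, the equation $Pu=F$ reads $\partial_yU=\mathcal AU+\tilde F$, where $\tilde F=(0,\Lambda^{-1}F)$. The operator $\mathcal A$ and its principal symbol are
$$\mathcal A=\begin{pmatrix}-e^j\partial_j&e\Lambda\\-\Lambda^{-1}\partial_je^{jl}\partial_l&-\Lambda^{-1}\partial_je^j\Lambda\end{pmatrix},\qquad A=-e^jz_jI+\begin{pmatrix}0&e|\zeta|\\ r/|\zeta|&0\end{pmatrix}.$$
Thus $\mathcal A=A_0(D)+[\hat{\mathcal A}]$. The amplitude $\hat{\mathcal A}$ differs from $\hat A_1$ only in that the order-zero factors $z_j/|\zeta|$ of the second row are evaluated at $\zeta+\xi$. Hence
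$$|\hat{\mathcal A}|\le C|\zeta|\mathsf v,\qquad|\hat{\mathcal A}-\hat A_1|\le C\mathsf f,\qquad \mathcal A=\operatorname{Op}(A)+O(1).$$
Away from $r_0=0$, the eigenvalues of $A$ are $\mu_\pm=-e^jz_j\pm\sqrt{er}$. A left eigenvector for $\mu_+$ is $\ell=(\mathsf n/|\zeta|,1)$, where $\mathsf n=\sqrt{r/e}$.

The Dirichlet problem for $P$, with $C_c^\infty$ data, has a unique smooth causal solution [3, §24.1]. The coefficients are constant for large $t$, so the weighted solution is in $H^\infty$ for every $\gamma>0$. For $F=0$, let $\mathcal N$ map $u|_{y=0}$ to $\partial_gu|_{y=0}$. Estimates proved for such data extend by density.

**Lemma 6.** *For small $\varepsilon$ and $\gamma\ge\gamma_s$,*
$$\mathcal E:=\gamma\|U\|^2+|U(0)|^2\le C\big(|U_1(0)|^2+\gamma^{-1}\|\tilde F\|^2\big),\tag{10}$$
*and the same holds for $\Lambda U,\Lambda\tilde F$. Moreover, given $\varsigma>0$, for $\varepsilon\le\varepsilon(\varsigma)$ and $\gamma\ge\gamma_s(\varsigma)$,*
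$$|\Lambda^{-1}(\mathcal N+\mathsf n_0(D))a|\le\varsigma|a|,\qquad|(\mathcal N+\mathsf n_0(D))a|\le\varsigma|\Lambda a|.\tag{11}$$

*Proof.* By Lemma 5(4), it suffices to work in $L^2$ with the equation
$$\partial_yU=\operatorname{Op}(A)U+O_s(1)U+\tilde F.$$
Let $S$ be a smooth homogeneous Hermitian symbol of order 0 with $\operatorname{Re}(SA)=0$ on $\gamma=0$. Then $\operatorname{Re}(SA)$ is $\gamma$ times a symbol of order 0. Integrating $\frac d{dy}\langle\operatorname{Op}(S)U,U\rangle$ and using Lemma 5 gives
$$\Big|\langle S_0U,U\rangle|_{y=0}+2\int_0^\infty\!\langle\operatorname{Re}(S_0A_0)U,U\rangle dy\Big|\le\Big(C\varepsilon+\frac{C_s}\gamma\Big)\mathcal E+C\|\tilde F\|\|U\|.$$
Call the right side Err. The following three symbols qualify:
$$\frac1{|\zeta|}\begin{pmatrix}0&\overline{D(z)}\\D(z)&0\end{pmatrix},\qquad\begin{pmatrix}-\operatorname{Re}r/|\zeta|^2&0\\0&e\end{pmatrix},\qquad\frac\gamma{|\zeta|}\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
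For the first, $\operatorname{Re}(S_0A_0)\ge c\gamma$. For the second, it is off-diagonal and $O(\gamma)$. For the third, it equals $\gamma\operatorname{diag}(\operatorname{Re}r_0/|\zeta|^2,1)$. The first two give
$$
\begin{aligned}
c\gamma\|U\|^2&\le C|U_1(0)||U_2(0)|+\mathrm{Err},\\
|U_2(0)|^2&\le|\Lambda^{-1}\mathsf n_0(D)U_1(0)|^2+C\gamma\|U_1\|\|U_2\|+\mathrm{Err},
\end{aligned}\tag{12}
$$
and (10) follows.

For (11), take $\tilde F=0$. We must show $|\ell_0(D)U(0)|\le\varsigma|U_1(0)|$.

Let $0\le\chi\le1$ be a homogeneous cutoff, equal to 1 near $r_0=0$ and supported in $|\mathsf n_0|\le\varrho|\zeta|$. On its support $\gamma\le C\varrho|\zeta|$. The function $U'=\chi(D)U$ solves the same equation with a source bounded by $C_{s,\varrho}\|U\|$. For small $\varepsilon$ and large $\gamma$, the third symbol gives $\gamma\|U_2'\|^2\le C\varrho\,\mathcal E$. Then (12) gives $|\ell_0(D)U'(0)|^2\le C\sqrt\varrho\,\mathcal E$. Fix $\varrho$ small.

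Split $1-\chi$ into finitely many cutoffs $\chi_k$, each supported either near a hyperbolic point or where $\operatorname{Re}\mu_{+}\ge c|\zeta|$. Extend $\mu_+$ from the support by $\mu=\chi'\mu_++(1-\chi')\gamma$ in the first case, and by $\mu=\chi'\mu_++(1-\chi')|\zeta|$ in the second. In both cases, for large $\gamma$,
$$\operatorname{Re}\langle\operatorname{Op}(\mu)\mathsf u,\mathsf u\rangle\ge c\gamma|\mathsf u|^2 .\tag{13}$$
In the first case this follows from Lemma 5(1),(3), since $\operatorname{Re}\mu/\gamma$ is a symbol of order 0 that is bounded below at $v=0$. In the second it follows from Lemma 5(1) with $\beta=-1/2$. By Lemma 5(4), (13) also holds for the inner product with weight $W$. Integration in $y$ yields
$$|\mathsf u(0)|\le C\gamma^{-1/2}\|(\partial_y-\operatorname{Op}(\mu))\mathsf u\|.\tag{14}$$
For $\mathsf u=\operatorname{Op}(\chi_k\ell)U$, Lemma 5(2) bounds the right side by $C_{s,\varrho}\gamma^{-1/2}\|U\|$. Replacing $\ell$ by $\ell_0$ costs $C_\varrho\varepsilon|U(0)|$. With (10), this proves (11). ∎

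### 4.4. The key estimate

The critical frequencies cost a full derivative, so (11) is not enough there. The next lemma gains that derivative, although the second derivatives of $g$ have size $1/\varepsilon$.

**Lemma 7.** *The critical set has a conic neighbourhood $\Gamma_0$ with the following property. If $\chi$ is a fixed homogeneous cutoff supported in $\Gamma_0$, $\varepsilon$ is small, $L\ge1$ and $\gamma\ge\gamma_s+CL$, then*
$$|\chi(D)\mathcal Na+\operatorname{Op}(\chi\mathsf n)a|\le CL|a|+C\gamma^{-1}e^{-L}|\Lambda a| .$$

*Proof.* Let $\Gamma$ be a thin conic neighbourhood of the critical set. Let $\mu$ be an extension of $\mu_+|_\Gamma$ satisfying (13). For a row $K$ of operators, set
$$\mathcal HK=\partial_yK+K\mathcal A-\operatorname{Op}(\mu)K .$$
If $\partial_yU=\mathcal AU$, then $(\partial_y-\operatorname{Op}(\mu))KU=(\mathcal HK)U$. The corresponding matrix is
$$H=i\nu+A(v,\zeta)-\mu(v,\zeta+\xi).$$

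**Step 1: nonresonance.** Suppose $\zeta+\xi\in\Gamma$, and put $\mathcal Z=(z+i\xi,\mu_+(v,\zeta+\xi))$. This covector is null for $g$, so
$$\det H=e\,g(\mathcal Z-i\Xi,\mathcal Z-i\Xi)=-e\big(2i\,g(\mathcal Z,\Xi)+g(\Xi,\Xi)\big).\tag{15}$$
At $v=0$ and $\gamma=0$, the covector $\mathcal Z/i$ is real and null, and its ray leaves $y>0$ as time increases. It is therefore not parallel to $d\phi$. Non-parallel null covectors are not orthogonal, so $|g_0(\mathcal Z,d\phi)|\ge c|\zeta+\xi|$ if $\Gamma$ is thin. Also $|g_0(\Xi,\Xi)|\le C|\Xi|\mathsf d(\Xi)$.

Call $(\Xi,\zeta)$ *nonresonant* if $\mathsf d(\Xi)<c_1\min(|\Xi|,|\zeta+\xi|)$, where $c_1$ is small. At such points $|\det H_0|\ge c|\Xi||\zeta+\xi|$. Since $|H_0|\le C(|\Xi|+|\zeta+\xi|)$, we obtain
$$|H_0^{-1}|\le C/\min(|\Xi|,|\zeta+\xi|).\tag{16}$$
If in addition $|\Xi|\le|\zeta|/2$, then (15) and the adjugate formula give, for all small complex $v$,
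$$|H^{-1}|+|\zeta||\partial_\zeta H^{-1}|\le C/|\Xi| .\tag{17}$$

**Step 2: the weight.** Choose smooth real functions $\chi_1,\chi_2$, homogeneous of degree 0, as follows. The function $\chi_1$ is supported in $\Gamma$. On $\Gamma_0$ we have $\chi_1=1$ and $\chi_2=0$. On $\operatorname{supp}\nabla\chi_1$ we have $\chi_2=1$. Put
$$m=|\zeta|\,\chi_1\,e^{-L\chi_2^2}.$$
Then $|\partial^\alpha m|\le C_\alpha L^{|\alpha|/2}|\zeta|^{1-|\alpha|}$, and
$$\nabla m=m\,\big(\nabla\log|\zeta|-L\nabla(\chi_2^2)\big)+e^{-L}|\zeta|\nabla\chi_1 .\tag{18}$$
Let $q=m\ell$ and $Q=\operatorname{Op}(q)$. Since $qA=\mu q$, formula (9) gives exactly $\mathcal HQ=[E]$, where
$$E=\big(i\nu+\mu(v,\zeta)-\mu(v,\zeta+\xi)\big)\hat q_1+q(v,\zeta+\xi)\hat{\mathcal A}-q(v,\zeta)\hat A_1.\tag{19}$$
We claim that there are operators $K,Z=O(L)$ with
$$\mathcal HQ=\mathcal HK+ZQ+O(L^{3/2})+O(e^{-L})\Lambda .\tag{20}$$
Let $\varrho$ be a smooth function of $|\Xi|/|\zeta|$, equal to 1 for $|\Xi|\le c_2|\zeta|$ and to 0 for $|\Xi|\ge2c_2|\zeta|$, where $c_2$ is small. We treat $(1-\varrho)E$ and $\varrho E$ separately.

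**Step 3: the region $|\zeta|\le C|\Xi|$.** Let $k(\Xi,\zeta)=O(\mathsf f)$ be supported in this region, and let $|k'(\Xi,\zeta)|\le C|\zeta|\mathsf v$. In the double integral representing $[k][k']$ or $[k'][k]$, the amplitude is bounded by
$$C\,\mathsf f(\Xi)(|\Xi|+|\Xi'|)\mathsf v(\Xi')\le C(1+\varepsilon|\Xi|)\,\mathsf f(\Xi)\,\mathsf f(\Xi').$$
Both products are therefore $O(1)$, by (7). For rows and for scalars $k$ respectively, this gives
$$\mathcal H[k]=[kH_0]+O(1),\qquad[k]Q=[kq_0]+O(1).\tag{21}$$

In this region $|E|\le C|\Xi|\mathsf f$. By (7) and (8), we may set $v=0$ in (19) at the cost of $O(1)$. The identity $qA=\mu q$ gives
$$q_0\hat A_1+\hat q_1A_0-\mu_0\hat q_1-\hat\mu_1q_0=(\mu_1q_1-q_1A_1)^\wedge .$$
The right side is $O(|\Xi|^2\,\mathsf v*\mathsf v)$, and so also contributes $O(1)$. What remains is
$$(1-\varrho)\big(\hat q_1H_0-\hat\mu_1q_0+q_0(\zeta+\xi)\hat{\mathcal A}\big).$$

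By (21), the first two terms have the forms $\mathcal HK+O(1)$ and $ZQ+O(1)$, with $K,Z=O(1)$.

The third term is $O(|\zeta+\xi|\,\mathsf f)$ and is supported where $\zeta+\xi\in\Gamma$. In this region $|\zeta+\xi|\le C\min(|\Xi|,|\zeta+\xi|)$. Outside the nonresonant set the term is therefore $O(\mathsf d\,\mathsf f)$, and contributes $O(1)$ by (7). On the nonresonant set it equals $kH_0$ with $k=O(\mathsf f)$, by (16), and (21) applies.

**Step 4: the region $|\Xi|\le2c_2|\zeta|$.** Write $k\in\mathcal S(\beta)$ if $|k|+|\zeta||\partial_\zeta k|\le C\beta\,\mathsf f$. Apply the proof of Lemma 5(2) for each fixed $\Xi$, and use that multiplication by $\partial_yv$ is $O(1)$. This gives
$$\mathcal H[k]=[kH]+O(\beta),\qquad[k]Q=[kq]+O(\beta)\qquad(k\in\mathcal S(\beta)).\tag{22}$$

Since $\hat q_1=m\hat\ell_1$, we can write
$$E=mE'+\big(m(\zeta+\xi)-m(\zeta)\big)\ell(v,\zeta+\xi)\hat{\mathcal A},$$
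where $E'$ is (19) with $\ell$ in place of $q$. In this region $E'\in\mathcal S(1)$. Expand the difference of $m$ to first order in $\xi$ and use (18). The result is
$$\varrho E=m\,\alpha+E''+E''',$$
where $E''$ comes from the Taylor remainder and
$$\alpha\in\mathcal S(L),\quad|E''|\le CL|\Xi|\mathsf f,\quad|\zeta||\partial_\zeta E''|\le CL^{3/2}|\Xi|\mathsf f,\quad|E'''|\le Ce^{-L}|\zeta|\mathsf f .$$
Multiply $\alpha$ by a cutoff equal to 1 on $\operatorname{supp}m$. If $c_2$ is small, then $\zeta$ and $\zeta+\xi$ lie in $\Gamma$ on the supports of all three terms. We treat them in turn.

* By (8), $[E''']=O(e^{-L})\Lambda$.
* In this region, nonresonance is a condition on $\Xi$ alone. Where it fails, $E''=O(L\,\mathsf d\,\mathsf f)$ contributes $O(L)$. Where it holds, (17) shows that $k=E''H^{-1}$ satisfies $|k|\le CL\mathsf f$ and $k\in\mathcal S(L^{3/2})$. Then (22) applies.
* Let $\Pi_\pm$ be the eigenprojectors of $A(v,\zeta)$. We have $\Pi_-H=d_-\Pi_-$, where $d_-=i\nu+\mu_-(v,\zeta)-\mu_+(v,\zeta+\xi)$ and $|d_-|\ge c|\zeta|$. So $m\alpha\Pi_-=kH$ with $k=m\alpha\Pi_-/d_-$, and this $k$ satisfies the same two bounds.
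* The rows of $\Pi_+$ are multiples of $\ell$. So $m\alpha\Pi_+=kq$ with a scalar $k\in\mathcal S(L)$. By (22), this term is $ZQ+O(L)$.

This proves (20).

**Step 5: conclusion.** Let $U$ solve the homogeneous equation with $U_1(0)=a$, and put $\mathsf u=(Q-K)U$. By (20),
$$(\partial_y-\operatorname{Op}(\mu)-Z)\mathsf u=O(L^2)U+O(e^{-L})\Lambda U .$$
For $\gamma\ge\gamma_s+CL$, estimates (13) and (14) hold with $\operatorname{Op}(\mu)+Z$ in place of $\operatorname{Op}(\mu)$. With (10), we get
$$|QU(0)|\le CL|a|+C\gamma^{-1}\big(L^2|a|+e^{-L}|\Lambda a|\big).$$
Finally, $\chi(D)Q=\operatorname{Op}(\chi q)+O(1)$. Since $m=|\zeta|$ on $\Gamma_0$, we have $\operatorname{Op}(\chi q)U(0)=\operatorname{Op}(\chi\mathsf n)a+\chi(D)\mathcal Na$. ∎

### 4.5. Proof of Theorem 4

Subtract the solution of $Pu=F$ with zero Dirichlet data. By (10), both this solution and its conormal trace are bounded by $C\|F\|$. We may thus assume $F=0$. The problem becomes
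$$(\mathbb B+\mathbb D_\delta)a=\Phi,\qquad\mathbb B=B^j\partial_j+B^y\mathcal N+b,$$
where $\mathcal N$ acts by $\mathcal N_\iota$ on the component $a_\iota$. For $0\le\vartheta\le1$ put
$$\mathbb B_\vartheta=(1-\vartheta)\mathbb L_0(D)+\vartheta\mathbb B,\qquad\mathbb L=(1-\vartheta)\mathbb L_0+\vartheta(B^jz_j-B^y\mathsf n).$$
Let $L=\log(1/\delta)$ and $\Phi=(\mathbb B_\vartheta+\mathbb D_\delta)a$. We prove, uniformly in $\vartheta$, that
$$\gamma|a|+\delta|\Lambda a|\le C|\Phi|.\tag{23}$$
We use a fixed finite homogeneous partition of unity.

*Away from the critical set.* By Lemma 5(1), (6) and (11), the operator $\mathbb B_\vartheta+\mathbb D_\delta-\mathbb L_0(D)$ is both $O(\varsigma)\Lambda$ and $\Lambda\,O(\varsigma)$, provided $\varepsilon,\delta,1/\gamma$ are small. If $\chi$ vanishes near the critical set, applying $(\chi\mathbb L_0^{-1})(D)$ gives
$$\gamma|\chi(D)a|+\delta|\Lambda\chi(D)a|\le C|\Phi|+C\varsigma(\gamma|a|+\delta|\Lambda a|).\tag{24}$$

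*Near a critical point.* The matrix $\mathbb L$ is holomorphic in $\gamma+i\tau$, and $\mathbb L/i$ is real for $\gamma=0$ and real $v$. By (WR) and the implicit function theorem, $\det\mathbb L$ is a nonvanishing multiple of
$$\pi=\gamma+i(\tau+\mathsf c(v,\eta)),$$
with $\mathsf c$ real. Hence $\mathbb J=\pi\mathbb L^{-1}$ is locally a symbol of order 0. Put $\mathbb J^\delta=\mathbb J_0(\zeta^\delta)+\mathbb J_1$. Then
$$\mathbb J^\delta(\mathbb L+\mathbb D_\delta)=\pi+\delta|\eta|+(\mathbb J_0(\zeta^\delta)-\mathbb J_0)\mathbb L_1+\mathbb J_1\mathbb D_\delta .$$
The last two terms are $\delta$ times a symbol of order 1 that vanishes at $v=0$.

Let $\chi$ be supported near the critical point, and let $\chi'$ be a slightly larger cutoff. By Lemma 7, Lemma 5(2) and (10),
$$|\chi(D)\mathbb B_\vartheta a-\operatorname{Op}(\chi\mathbb L)a|\le CL|a|+C\gamma^{-1}\delta|\Lambda a| .$$
Put $a'=\chi(D)a$, $\mathsf M=\gamma+\delta|D_x|$ and $\mathsf T=i\operatorname{Op}(\chi'(\tau+\mathsf c))$. Applying $\operatorname{Op}(\chi'\mathbb J^\delta)\chi(D)$ to the equation gives
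$$|(\mathsf M+\mathsf T)a'|\le C|\Phi|+CL|a|+C(\varepsilon+\gamma^{-1})\delta|\Lambda a|.\tag{25}$$
The operator $\mathsf T$ is skew-adjoint up to $O_s(1)$, and its commutator with $|D_x|$ is $O(1)\Lambda$. Also $|\zeta|\le C|\eta|$ on $\operatorname{supp}\chi$. Therefore
$$|\operatorname{Re}\langle\mathsf Ta',\mathsf Ma'\rangle|\le C_s|a'||\mathsf Ma'|\le C_s\gamma^{-1}|\mathsf Ma'|^2 .$$
Pairing with $\mathsf Ma'$ shows that the left side of (25) is at least $c(\gamma|a'|+\delta|\Lambda a'|)$.

Sum (24) and (25) over the partition. Choose first $\varsigma$, then $\varepsilon_0,\delta_0$ small, and then $C_0,\gamma_s$ large. This gives (23).

*Existence.* The operators $\mathbb B_\vartheta+\mathbb D_\delta$ map $\{|\Lambda a|<\infty\}$ to $\{|\Phi|<\infty\}$ and are norm-continuous in $\vartheta$. They preserve support in $t\ge t_0$, for every $t_0$. For $\vartheta=0$ the inverse is the causal multiplier $\mathbb L_0(\zeta^\delta)^{-1}$. By (23) and the method of continuity, they are all isomorphisms, on the whole spaces and on each of these subspaces.

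The subspaces increase with $\gamma$ and are largest for $s=0$. By uniqueness, the solution does not depend on $s,R,\gamma$. The bound on $u$ follows from (10). ∎

## 5. Exact solutions

Here $\|\cdot\|_s$ is the ordinary space-time Sobolev norm on a time interval $[T_1,T_2]\subset[0,T]$, including the boundary components. The sign $\lesssim$ allows a factor $C_s\varepsilon^{-K_s}$. Fix a large integer $k=k(d)$, and put $\kappa=1/100$.

### 5.1. An approximate inverse

Let $\mathbf u=\mathbf u^b+\mathbf w$ with $\|\mathbf w\|_k\le\varepsilon^K$, where $K$ is large and fixed. Put $r=\mathcal P(\mathbf u)$ and $M_s=1+\|\mathbf w\|_{s+k}$. Moser's inequalities give $\|r\|_s\lesssim M_s$.

For a variation $h=(\dot u,\dot\psi)$, use Alinhac's good unknown $\tilde u=\dot u-\dot\Psi\,u_y/J$ [1]. The interior residual $r_\iota$ is $J$ times the pullback of $\operatorname{div}f(d\varphi)$. Differentiating this identity gives
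$$\mathcal P'(\mathbf u)h=\Big(P\tilde u+\partial_y(\dot\Psi\,r_\iota/J),\ \ \mathbf B(\tilde u,\dot\psi)\Big).\tag{26}$$
Here $P,\mathbf B$ have the form (5), with $g=J\,\mathsf K^{-1}f'\,\mathsf K^{-T}$. The coefficients $g,B$ are smooth functions of the first derivatives of $u,\Psi$, and equal $g_0,B_0$ at zero. The coefficient $b$ is linear in the second derivatives.

We verify (H). At $\mathbf u^b$,
$$g-g_0=\varepsilon g_1(X,\phi/\varepsilon)+\varepsilon^2g_2^\varepsilon(X,\phi/\varepsilon,\phi'/\varepsilon),$$
with profiles bounded in $H^\infty$. Extend the profiles to all $X$, with compact support in $t$, and expand them in Fourier series.

For the $n$-th harmonic of $g_1$, use $\mathsf d(\Xi)\le|\Xi-n\,d\phi/\varepsilon|$. For $g_2^\varepsilon$, use $\mathsf d\le|\Xi|$, which costs one factor $1/\varepsilon$. This gives the first inequality of (H) for $W=1$, with a constant $N_0$ determined by the profiles on $[0,T]$. The second follows in the same way. Inserting a factor $|\Xi|^s$ costs $C_s\varepsilon^{-s}$.

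Next, extend from $[T_1,T_2]$ the difference between the coefficients at $\mathbf u$ and at $\mathbf u^b$. By the Sobolev and Moser inequalities, its contribution to these integrals, with the factor $|\Xi|^s$, is $\lesssim\|\mathbf w\|_{s+k}$. Since $W\le2+C_s(|\Xi|/R)^s$, hypothesis (H) holds for small $\varepsilon$ with
$$N=2N_0+1,\qquad R_s^{\,s}\lesssim M_s .$$
In particular, $C_0$ in Theorem 4 does not depend on $s$ or on the subinterval. Divide $[0,T]$ into equal subintervals with $C_0(T_2-T_1)\le\kappa/2$.

**Lemma 8.** *Suppose $r$ is flat at $t=T_1$, and let $\delta\le\delta_0$. There is $h\in H^\infty$, flat at $T_1$, such that*
$$\|h\|_0\lesssim\delta^{-\kappa}\|r\|_0,\qquad\|h\|_s\lesssim\delta^{-\kappa}M_s\quad(s\ge2),$$
$$\|\mathcal P'(\mathbf u)h+r\|_0\lesssim\big(\delta^{1/2-\kappa}M_2+\|h\|_k\big)\|r\|_k .$$

*Proof.* Translate $T_1$ to 0. Extend $r$ by zero to the past, and past $T_2$ by an extension operator bounded on every $H^s$. Apply Theorem 4 with data $-r$ and $\gamma=\gamma_s+C_0\log(1/\delta)$.

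Removing the weight costs a factor at most $\gamma^se^{\gamma T_2}\le C_s\delta^{-\kappa}$. Since $R^sW=(R+|\zeta|)^s$, the tangential $H^s$ norms of $\tilde u$ and $a$ are
$$\lesssim\delta^{-\kappa}(\|r\|_s+M_s\|r\|_0).$$
To estimate normal derivatives, solve $P\tilde u=-r_\iota$ for $\partial_y^2\tilde u$, differentiate, and interpolate the mixed derivatives. For $s\ge2$ this gives
$$\|\tilde u\|_s\le C_s\big(\|\tilde u\|_{L^2_yH^s}+\|r\|_s+\|g\|_{W^{s,\infty}}(\|\tilde u\|_0+\|r\|_0)\big).$$
The bounds on $h$ follow. By (26),
$$\mathcal P'(\mathbf u)h+r=\big(\partial_y(\dot\Psi r_\iota/J),\,-\mathbb D_\delta a\big),$$
and (6) gives the last bound. ∎

### 5.2. The iteration

Suppose that $\mathbf u_0-\mathbf u^b=O(\varepsilon^\infty)$ and that $\mathcal P(\mathbf u_0)$ is flat at $T_1$.

Let $S_\lambda$ be smoothing operators that preserve flatness at $T_1$. Such operators are obtained by extension, followed by convolution at scale $1/\lambda$ with a test function supported in $t\ge0$. We take this function with integral 1 and with vanishing moments of orders $1,\dots,200k$. Define
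$$\rho_0=\|\mathcal P(\mathbf u_0)\|_0+e^{-1/\varepsilon},\qquad\rho_{n+1}=\rho_n^{5/4},\qquad\lambda_n=\rho_n^{-\kappa/k},$$
$$\mathbf u_{n+1}=\mathbf u_n+S_{\lambda_n}h_n,$$
where $h_n$ is given by Lemma 8 at $\mathbf u_n$, with $\delta=\rho_n$. Write $r_n$ and $M_{n,s}$ for the corresponding quantities.

Since $\rho_0=O(\varepsilon^\infty)$, each factor hidden in $\lesssim$ is at most $\rho_n^{-\kappa}$ when $\varepsilon\le\varepsilon_s$. We prove by induction that, for $2\le s\le200k$,
$$\|r_n\|_0\le\rho_n,\qquad M_{n,s}\le\rho_n^{-12\kappa},\qquad\|\mathbf u_n-\mathbf u^b\|_k\le\varepsilon^K .$$

First, $M_{n+1,s}\le M_{n,s}+C_s\lambda_n^k\|h_n\|_s$, so
$$M_{n+1,s}\lesssim\rho_n^{-2\kappa}M_{n,s}.\tag{27}$$
Hence $M_{n+1,s}\le\rho_n^{-15\kappa}=\rho_{n+1}^{-12\kappa}$.

Next, both $h_n$ and $r_n$ are bounded by $\rho_n^{0.98}$ in $H^0$ and by $\rho_n^{-0.14}$ in $H^{200k}$. By interpolation, both are bounded by $\rho_n^{0.97}$ in $H^k$. Summing over $n$ gives the third assertion.

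Finally, Taylor's formula gives
$$
\begin{aligned}
\|r_{n+1}\|_0&\lesssim\|r_n+\mathcal P'(\mathbf u_n)h_n\|_0+\|(1-S_{\lambda_n})h_n\|_k+\|h_n\|_k^2\\
&\lesssim\rho_n^{1.34}+\rho_n^{1.85}+\rho_n^{1.94}.
\end{aligned}
$$
So $\|r_{n+1}\|_0\le\rho_{n+1}$ for small $\varepsilon$, and the induction closes.

Estimate (27) holds for every $s\ge2$. For fixed $s$ and $\varepsilon$, its hidden factor is at most $\rho_n^{-\kappa}$ for all but finitely many $n$. Thus $M_{n,s}\le C(s,\varepsilon)\rho_n^{-12\kappa}$, with $C(s,\varepsilon)=1$ for $\varepsilon\le\varepsilon_s$. Interpolation between $H^0$ and $H^{2s}$ gives $\|h_n\|_s\le C'(s,\varepsilon)\rho_n^{0.4}$, where $C'$ stays bounded as $\varepsilon\to0$.

Therefore $\mathbf u_n$ converges in $H^\infty$ to an exact solution on $[T_1,T_2]$. Its difference from $\mathbf u_0$ is $O(\varepsilon^\infty)$ and flat at $T_1$.

### 5.3. Proof of Theorem 3

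*Existence.* Near $t=0$, the family $\mathbf u^a$ has $\psi=0$ and satisfies the boundary conditions exactly. The interior equations determine a formal Taylor series in $t$ from the Cauchy data. By induction, its coefficients differ from those of $\mathbf u^a$ by $O(\varepsilon^\infty)$ families supported in $y\ge t_0$.

Apply Borel's lemma in the Fréchet space of such families. It gives $\mathbf u_0=\mathbf u^a+O(\varepsilon^\infty)$, with the same Cauchy data and with $\mathcal P(\mathbf u_0)$ flat at $t=0$.

Section 5.2 gives a solution on the first subinterval. Extend its difference from $\mathbf u^b$ to $[0,T]$ as an $O(\varepsilon^\infty)$ family. The new residual is flat at the end of that subinterval, so we can repeat the argument. The number of subintervals does not depend on $\varepsilon$, and we reach $T$.

*Uniqueness.* Fix $\varepsilon$, and let $h$ be the difference between another solution and $\mathbf u$. Since $\mathbb L_0(1,0,0)$ is invertible, some boundary condition can be solved for $\psi_t$. The equations then determine all time derivatives at $t=0$, so $h$ is flat there.

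Suppose $h\neq0$, and let $T_1$ be maximal with $h=0$ on $[0,T_1]$. The quantity $\mathcal P'(\mathbf u)h$ is quadratic in $h$. For $T_2$ close to $T_1$, Theorem 4 with $s=0$, causality, (6) and (26) give
$$\|h\|_0\le C\delta^{-\kappa}\big(\|h\|_k^2+\sqrt\delta\,\|h\|_k\big).$$
Interpolation gives $\|h\|_k\le C\|h\|_0^{0.9}$. The constants are uniform as $T_2\downarrow T_1$, because $h$ extends by zero to the past. Taking $\delta=\|h\|_0$ yields $\|h\|_0\le C\|h\|_0^{1.39}$. This is impossible as $T_2\downarrow T_1$. ∎

## 6. The vortex sheet

### 6.1. Reduction to (2)

Let $Y=\pm x_2$ and $D_\pm=\partial_t\pm M\partial_x$, and write the velocity as $(\pm M,0)+\nabla\varphi_\pm$. Let $\mathsf h$ be the enthalpy, with $\mathsf h'=p'/\rho$ and $\mathsf h(1)=0$. Define the density by Bernoulli's law
$$\mathsf h(\rho)=-D_\pm\varphi_\pm-\tfrac12|\nabla\varphi_\pm|^2 .$$
The Euler equations then reduce to conservation of mass, $\operatorname{div}f_\pm=0$, with
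$$f_\pm=\rho\,(1,\pm M+\varphi_x,\varphi_Y)-(1,\pm M,0).$$
Up to a constant, $f_\pm$ is the gradient of $-p$ with respect to $d\varphi$, so $f_\pm'$ is symmetric. The linearized operator is $\Delta-D_\pm^2$. The boundary conditions are
$$\partial_Y\varphi_\pm=\pm(D_\pm\psi+\partial_x\varphi_\pm\,\partial_x\psi),\qquad\mathsf h_+=\mathsf h_- .$$
This is (2) with $G=0$.

### 6.2. Verification of (WR)

This computation is classical (see [2, 8]). With $\mathsf n_\pm^2=D_\pm^2+\eta^2$, the Lopatinskii determinant is, up to sign,
$$\mathsf n_+D_-^2+\mathsf n_-D_+^2=(\mathsf n_++\mathsf n_-)(\mathsf n_+\mathsf n_--\eta^2).$$
It does not vanish for $\eta=0$. By homogeneity and conjugation we may take $\eta=1$ and $\gamma+i\tau=-ic$, with $c$ complex. Then $\mathsf n_\pm^2=1-m_\pm^2$.

The first factor can vanish only if $m_+^2=m_-^2$, that is, if $c=0$. It does vanish there.

The second factor can vanish only if $m_+^2m_-^2=m_+^2+m_-^2$, that is, if $c^2=M^2+1\pm\sqrt{4M^2+1}$. For $M>\sqrt2$ these values of $c$ are real and nonzero. They are hyperbolic, because $m_+^{-2}+m_-^{-2}=1$. At such points $\mathsf n_+\mathsf n_-=-\omega_+\omega_-$, which is positive exactly when $c^2<M^2$. This selects $c=\pm c_*$.

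Near the three zeros, the determinant is a nonzero multiple of $\Theta(M-c)+\Theta(-M-c)$. So $\Theta(m_-)=-\Theta$, and a zero is simple exactly when $\mathcal D\ne0$. We have
$$\Theta'=\frac m\omega\Big(2-\frac{m^2}{\omega^2}\Big)=-\sqrt{1+\omega^{-2}}\,(1-\omega^{-2}).$$
For $c=0$, $\omega_\pm^2=M^2-1>1$, so $\mathcal D<0$. For $c=\pm c_*$, the numbers $|\omega_\pm|$ are $\varkappa$ and $1/\varkappa$ in some order, with $\varkappa>1$, and
$$\mathcal D=\sqrt{1+\varkappa^2}\,(\varkappa^2-1)(1-\varkappa^{-3})>0.\tag{28}$$
Hence (WR) holds.

### 6.3. Proof of Theorem 1

It remains to identify (4) with (1). Normalize $\sigma=\partial_\theta\psi_2$. The leading radiated and incident pressures are $p^\pm=-m_\pm w_\pm$ and $q^\pm=-m_\pm w'_\pm$.

Since $\rho=1+\mathsf h+\frac12(3-2\mathcal G)\mathsf h^2+\dots$, the quadratic part of $d\phi\cdot f(w\,d\phi)$ is $-\mathcal Gm^3w^2$. Let $\equiv$ denote equality modulo terms independent of $\theta$. Then $(E_2)$ reads
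$$(mD-\partial_x-\omega\partial_y)u_2+\tfrac12\mathcal Gm^3w^2\equiv0 .\tag{29}$$
Its $\theta$-derivative is the Burgers equation for $p^\pm$ in (1). The first-order boundary conditions give $w=\pm(m/\omega)\sigma$, that is, $p^\pm=-\Theta\sigma$.

On the sheet, the coefficients of $\varepsilon^2$ in $d\varphi$ and $d\psi$ have the forms $du_2+w_3\,d\phi+w'd\phi'$ and $d\psi_2+\sigma_3\,d\phi_0$. At order $\varepsilon^2$, the kinematic condition and the enthalpy are
$$\partial_yu_2+\omega(w_3-w')=\pm(m\sigma_3+D\psi_2+w\sigma),$$
$$-\mathsf h_2=Du_2+m(w_3+w')+\tfrac12m^2w^2 .$$
Eliminate $w_3$. Then use (29), $u_2\equiv\pm(m/\omega)\psi_2$, and $D=(\partial_t+c\partial_x)+m\partial_x$. This gives
$$
\begin{aligned}
-\mathsf h_2\equiv{}&2mw'\pm\Theta(m)(\sigma_3+\partial_x\psi_2)\pm\Theta'(m)(\partial_t+c\partial_x)\psi_2\\
&+(1-\tfrac12\mathcal G\Theta^2)(1+\omega^{-2})\sigma^2+\tfrac12\Theta^2\sigma^2 .
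\end{aligned}
$$
Equate the values on the two sides and differentiate in $\theta$. The terms in $\sigma_3+\partial_x\psi_2$ cancel, and we obtain the second equation of (1).

As initial data, take a Borel sum of the Cauchy data of (3). These do not depend on $T$. Theorem 3 gives the exact solution. The flattened normal variable differs from $\pm(x_2-\psi)$ by $O(\varepsilon^2)$, with gradient $O(\varepsilon)$, so the expansions take the stated form. ∎

### 6.4. Proof of Corollary 2

Put $\beta=2\mathcal K/\mathcal D$ and $\beta_\pm=\mathcal Gm_\pm\Theta$. These are the Burgers coefficients for $\sigma$ and for $-p^\pm/\Theta$. We have $\Theta=-(\varkappa+\varkappa^{-1})$ and $\beta_+<0<\beta_-$. By (28),
$$\beta=\frac{(\mathcal G\Theta^2-2)\sqrt{1+\varkappa^2}}{\varkappa^2(1-\varkappa^{-3})},\qquad\beta_-=\frac{\mathcal G(1+\varkappa^2)^{3/2}}{\varkappa^2}.$$
The hypothesis of the corollary is exactly $\beta>\beta_-$.

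Choose $\sigma_0\in C_c^\infty(\mathbb R\times\mathbb T)$, with zero mean in $\theta$, such that $\min\partial_\theta\sigma_0=-1/\beta$ and $\max\partial_\theta\sigma_0<1/|\beta_+|$. Let $\sigma_f$ solve the unforced second equation of (1) with data $\sigma_0$. By characteristics,
$$\min\partial_\theta\sigma_f(t)=-\frac1{\beta(1-t)},\qquad\partial_\theta\sigma_f\le\max\partial_\theta\sigma_0 .$$

Put $\sigma=\chi(t)\sigma_f$, where $0\le\chi\le1$ vanishes near $t=0$ and equals 1 for $t\ge1/2$. Then $\sigma$ solves the second equation of (1) with a smooth, compactly supported source of zero mean. Take $q^-=0$, define $q^+|_{y=0}$ from this source, and transport it back to $t=0$ to obtain $q_0^+$.

A radiated characteristic emitted at time $t$ has Jacobian $1+\beta_\pm(t'-t)\,\partial_\theta\sigma(t)$ at time $t'$. The bounds above keep this positive for $t\le t'\le1$. Hence $T_*=1$. By Theorem 1, $\partial_x^2\psi=\partial_\theta\sigma+O(\varepsilon)$, and the corollary follows. ∎
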